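\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\rj}{\llbracket\bar\rho\rrbracket}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathrm T^2}
\newcommand{\Sv}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\n}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\Lin}{\mathscr L}
\newcommand{\Q}{\mathscr Q}
\newcommand{\bc}{\mathbf c}
\newcommand{\f}{\mathbf f}
\newcommand{\NL}{\mathbf N}

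\title[Compressible viscous--inviscid internal waves]{The compressible viscous--inviscid internal wave problem: global existence and the Kelvin--Helmholtz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a layer of compressible inviscid fluid sliding over a layer of compressible viscous fluid in a three-dimensional periodic channel. Gravity acts in the bulk and surface tension acts on the free interface. The inviscid flow is irrotational and subsonic, and its equations contain no damping. We identify the threshold for nonlinear stability against the combined Rayleigh--Taylor and Kelvin--Helmholtz mechanisms. On the stable side, provided the equilibrium sound speed of the inviscid layer does not decrease away from the interface, small smooth perturbations give global classical solutions that decay at any prescribed algebraic rate. In particular, contact with a viscous layer prevents shock formation in the compressible Euler equations. On the other side of the threshold the equilibrium is nonlinearly unstable. The threshold does not depend on the viscosities.
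\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation in Eulerian coordinates}

Let $\T=(\R/2\pi L_1\mathbb Z)\times(\R/2\pi L_2\mathbb Z)$ and $b,\ell>0$. Two immiscible barotropic fluids occupy
\[
\Omega_-(t)=\{y\in\T\times\R: -b<y_3<\eta(y_1,y_2,t)\},\qquad \Omega_+(t)=\{y\in\T\times\R:\eta(y_1,y_2,t)<y_3<\ell\}.
\]
The fluid $(-)$ is viscous, with density $\rho_-$ and velocity $u$. The fluid $(+)$, which we call the gas, is inviscid, with density $\rho_+$ and velocity $v$. The pressure laws $P_\pm$ are smooth, and $c_\pm^2:=P_\pm'(\rho_\pm)>0$. The viscous stress is
\[
\Sv u=\mu\big(\nabla u+\nabla u^T-\tfrac23\diverge u\,I\big)+\mu'\diverge u\,I,\qquad\mu>0,\ \mu'\ge0 .
\]
Write $\nabla_*$ for the horizontal gradient, $\n=(-\nabla_*\eta,1)$, and $\mathcal H=\diverge_*(\nabla_*\eta/|\n|)$. The equations of motion are
\begin{equation}\label{main}
\begin{cases}
\p_t\rho_-+\diverge(\rho_-u)=0,\quad \rho_-(\p_tu+u\cdot\nabla u)+\nabla P_-=\diverge\Sv u-g\rho_-e_3&\text{in }\Omega_-(t),\\
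\p_t\rho_++\diverge(\rho_+v)=0,\quad \rho_+(\p_tv+v\cdot\nabla v)+\nabla P_+=-g\rho_+e_3&\text{in }\Omega_+(t),\\
\p_t\eta=u\cdot\n=v\cdot\n,\quad (P_-I-\Sv u)\n=(P_+-\sigma\mathcal H)\n&\text{on }\{y_3=\eta\},\\
u=0\ \text{ on }\{y_3=-b\},\qquad v_3=0\ \text{ on }\{y_3=\ell\}.
\end{cases}
\end{equation}
The surface tension $\sigma$ is positive. We allow any $g\in\R$. After a reflection, $g<0$ describes an inviscid fluid lying beneath a viscous one.

The tangential velocity may jump across the interface. We consider flows in which the gas is irrotational, so that $v=U+\nabla\phi$ with $\phi$ periodic. The constant horizontal vector $U$ is the wind.

\subsection{Equilibria}

Fix smooth positive profiles $\bar\rho_-$ on $[-b,0]$ and $\bar\rho_+$ on $[0,\ell]$ with
\[
\p_3P_\pm(\bar\rho_\pm)=-g\bar\rho_\pm,\qquad P_+(\rho^+)=P_-(\rho^-),\qquad\text{where }\rho^\pm:=\bar\rho_\pm(0).
\]
We continue them slightly past $y_3=0$ by the same ODE. Then $(\rho_\pm,u,v,\eta)=(\bar\rho_\pm,0,U,0)$ solves \eqref{main}. We put
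\[
\rj=\rho^+-\rho^-,\qquad \bar c^2=P'(\bar\rho),\qquad m=\bar\rho/\bar c^2,\qquad\text{so that }\bar\rho'=-gm .
\]
Subscripts $\pm$ are dropped when the domain makes them clear. Throughout the paper the wind is subsonic:
\begin{equation}\label{subsonic}
|U|<\min_{[0,\ell]}\bar c_+ .
\end{equation}
For $0\ne k\in L_1^{-1}\mathbb Z\times L_2^{-1}\mathbb Z$ define
\[
Q_k(\psi)=\int_0^\ell\bar\rho|\psi'|^2+\big(\bar\rho|k|^2-m(U\cdot k)^2\big)|\psi|^2,\qquad\Lambda(k)=\min_{\psi(0)=1}Q_k(\psi),
\]
and
\begin{equation}\label{S}
S(k)=\sigma|k|^2-g\rj-\frac{(\rho^+\,U\cdot k)^2}{\Lambda(k)} .
\end{equation}
The three terms in $S$ come from capillarity, buoyancy, and the suction of the wind over a crest. By \eqref{subsonic}, $Q_k(\psi)\gtrsim\int|\psi'|^2+|k|^2|\psi|^2$. Hence $\Lambda(k)\gtrsim|k|$, and $S(k)>0$ for all but finitely many $k$.

\subsection{History and known results}

The global theory of viscous layers with a free boundary goes back to Beale \cite{B}. Guo and Tice \cite{GT} removed surface tension by a two-tier energy method. Wang, Tice and Kim \cite{WTK} found the sharp Rayleigh--Taylor criterion for two incompressible viscous layers. Jang, Tice and Wang \cite{JTW,JTW2} found it for two compressible viscous layers, and their work is our starting point. All of these results concern a state of rest, and all use viscosity in every layer.

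When both fluids are inviscid the interface is a vortex sheet. Short-time existence for compressible sheets is due to Coulombel and Secchi \cite{CS} in the two-dimensional supersonic case and to Stevens \cite{St} with surface tension. Lannes \cite{La} gave a nonlinear version of Kelvin's criterion for incompressible fluids. For a compressible gas there is a further obstacle to global existence. Between rigid walls, arbitrarily small smooth data can develop singularities, already for planar motions \cite{Lax}.

An inviscid wind over a viscous liquid is a classical model of wave generation; see Miles \cite{Mi}, Funada and Joseph \cite{FJ}, and the review \cite{RM}. In the linear theory, dissipation is known to move the threshold to the point where the static stiffness of the interface vanishes \cite{Be}. We know of no nonlinear global result for this model with a compressible gas.

The closest analytical work concerns a viscous fluid attached to an elastic body. Zhang and Zuazua \cite{ZZ} proved polynomial decay for a linear heat--wave system. Kukavica and O\.za\'nski \cite{KO} and Qin and Yao \cite{QY} obtained global solutions of moving-interface problems with added interior or boundary damping. Coutand \cite{Co} removed the damping when the solid obeys the linear wave equation. In \eqref{main} the hyperbolic phase is quasilinear and undamped, and it slips along the interface at a speed that need not be small.

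\section{Reformulation and main results}

\subsection{Reformulation in flattened coordinates}

Let $\Omega_-=\T\times(-b,0)$, $\Omega_+=\T\times(0,\ell)$ and $\Sigma=\T\times\{0\}$. Fix $\chi\in C_c^\infty(-b,\ell)$ equal to $1$ near $0$. Define an extension operator by $\widehat{\mathcal Pf}(k,x_3)=\chi(\langle k\rangle x_3)\hat f(k)$. It is bounded from $H^{n-1/2}(\Sigma)$ to $H^n(\Omega_\pm)$ for every integer $n\ge0$. Put $\theta=\mathcal P\eta$. For small $\eta$, the map $\Theta(x)=x+\theta e_3$ takes $\Omega_\pm$ diffeomorphically onto $\Omega_\pm(t)$. We write
\[
J=1+\p_3\theta,\qquad\A=(\nabla\Theta)^{-T},\qquad\n=J\A e_3=(-\nabla_*\theta,1),\qquad\bar\rho^\theta=\bar\rho(x_3+\theta).
\]
A subscript $\A$ on an operator means that $\nabla$ is replaced by $\A\nabla$. Note that $J=1$ on $\Sigma$ and that $\theta=0$ near the walls.

Let $h'(z)=P_+'(z)/z$. With a suitable normalization of $\phi$, the momentum equation for the gas is Bernoulli's law
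\begin{equation}\label{bern}
h(\rho_+)=h(\bar\rho_+(y_3))-\p_t\phi-U\cdot\nabla\phi-\tfrac12|\nabla\phi|^2 .
\end{equation}
Differentiating \eqref{bern} gives
\begin{equation}\label{wave}
-\rho_+^{-1}\big(\p_t\rho_++\diverge(\rho_+v)\big)=c_+^{-2}\big(\p_t^2\phi+2v\cdot\nabla\p_t\phi+v\otimes v:\nabla^2\phi+g\p_3\phi\big)-\Delta\phi .
\end{equation}
Our unknown on the fixed domain is
\[
Z=(p,u,\eta,\varphi),\qquad p=\big(P_-(\rho_-)-P_-(\bar\rho_-(y_3))\big)\circ\Theta,\qquad\varphi=\phi\circ\Theta .
\]
We keep the names $u,v,\rho_\pm,c_\pm$ for the compositions with $\Theta$. The mass defects
\[
\mathcal M_\pm=\int_{\Omega_\pm}(J\rho_\pm-\bar\rho_\pm)
\]
are conserved by \eqref{main}.

\subsection{Main results}

We measure the distance to equilibrium by
\[
\mathfrak E_s(t)=\|\eta\|_{H^s(\T)}+\|(\rho_--\bar\rho_-,u)\|_{H^s(\Omega_-(t))}+\|(\rho_+-\bar\rho_+,v-U)\|_{H^s(\Omega_+(t))}.
\]
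Smooth data are called \emph{compatible} if the time derivatives at $t=0$, computed from the equations, satisfy the differentiated boundary conditions to all orders. For example, data that agree with the equilibrium near the walls and near the flat interface are compatible.

\begin{theorem}\label{thm1}
Assume \eqref{subsonic}, that
\begin{equation}\label{stable}
S(k)>0\quad\text{for all }k\ne0,
\end{equation}
and that
\begin{equation}\label{mono}
\bar c_+\text{ is nondecreasing on }[0,\ell].
\end{equation}
For all integers $s\ge4$ and $K\ge1$ there exist $s'$ and $\delta,C>0$ with the following property. Let the initial data be smooth and compatible, with $v(0)=U+\nabla\phi_0$, $\mathcal M_\pm(0)=0$ and $\mathfrak E_{s'}(0)\le\delta$. Then \eqref{main} has a classical solution on $[0,\infty)$, with irrotational $v$, such that
\[
\mathfrak E_s(t)\le C(1+t)^{-K}\,\mathfrak E_{s'}(0)\qquad\text{for all }t\ge0 .
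\]
It is unique among the irrotational solutions that are small in the norm \eqref{tri}.
\end{theorem}

\begin{theorem}\label{thm2}
Assume \eqref{subsonic} and that $S(k)<0$ for some $k\neq0$. Then there is $\gamma_0>0$ such that, for every integer $s\ge4$, \eqref{main} has a classical solution on $(-\infty,0]$ with irrotational $v$, $\mathcal M_\pm=0$,
\[
\eta(0)\not\equiv0,\qquad\text{and}\qquad\mathfrak E_s(t)\le Ce^{\gamma_0t}\quad\text{for all }t\le0 .
\]
Thus perturbations that are arbitrarily small in $H^s$ produce an interface displacement of fixed size in $L^2$.
\end{theorem}

\begin{Remark}
For $U=0$, condition \eqref{stable} reads $\sigma>g\rj\max\{L_1^2,L_2^2\}$. This is the criterion of \cite{JTW}, which therefore survives the removal of one viscosity. For deep incompressible layers one has formally $\Lambda=\rho^+|k|$, and positivity of $S$ for all real $k$ becomes $\rho^+|U|^2<2\sqrt{g\sigma(\rho^--\rho^+)}$. Kelvin's inviscid criterion has the smaller factor $\rho^+\rho^-/(\rho^++\rho^-)$ in place of $\rho^+$.
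\end{Remark}

\begin{Remark}
Condition \eqref{mono} is equivalent to $gP_+''(\bar\rho_+)\le0$. It holds for an isothermal gas above a viscous liquid, for every convex pressure law when the inviscid fluid lies beneath the viscous one, and for every pressure law when $g=0$. It prevents sound from being trapped away from the interface. It fails for $P_+=\rho^\gamma$ with $\gamma>1$ and $g>0$, and we make no stability claim in that case. We also leave open the borderline case $\min S=0$.
\end{Remark}

\begin{Remark}
The compressibility of the viscous layer is essential. If that layer were incompressible, planar motions would leave it at rest. The gas would then lie between rigid walls, where the singularities of \cite{Lax} occur.
\end{Remark}

\subsection{Strategy and plan of the paper}

Sound of high frequency is almost totally reflected by the viscous layer. The dissipation therefore controls the gas only with a loss of derivatives, while the gas equation is quasilinear. We combine an estimate that loses no derivatives with a decay estimate that loses many, in the spirit of \cite{GT}.

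\textbf{Energy positivity:} The wind contributes an indefinite interface term to the energy. Minimizing over the gas potential leaves exactly $S(k)$ as the stiffness of the interface.

\textbf{Comparison estimates:} We count time and space derivatives equally in both fluids. Vertical derivatives are recovered from horizontal and temporal ones by the device of Matsumura and Nishida \cite{MN}. The viscous layer supplies a normal velocity in $L^2_tH^{1/2}(\Sigma)$ and can accept a pressure in $L^2_tH^{-1/2}(\Sigma)$. A trace estimate of Miyatake type \cite{Miy} shows that the gas returns precisely this regularity, so the coupling loses nothing.

\textbf{Decay estimates:} In the Laplace--Fourier variables, the dissipation controls both the pressure and the normal velocity of the gas on $\Sigma$. Condition \eqref{mono} lets us carry this information across the gas layer with only a polynomial loss.

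\textbf{Construction of solutions:} We iterate on the whole time axis, so no separate local theory is needed.

Section \ref{sec3} rewrites the problem and estimates the nonlinear terms. Sections \ref{sec4} and \ref{sec5} contain the energy and comparison estimates. Section \ref{sec6} assembles the a priori estimates, and Section \ref{sec7} proves the theorems.

\subsection{Definitions and terminology}

We write $\p=(\p_0,\dots,\p_3)$ with $\p_0=\p_t$, and sum repeated indices $i,j$ from $0$ to $3$. The symbol $\bp^\alpha$ denotes a derivative of order $|\alpha|$ in $(t,x_1,x_2)$. We set
\[
D=\p_t+U\cdot\nabla,\qquad\G=-\sigma\Delta_*-g\rj,\qquad\tau=t+2 .
\]
Powers of $\tau$ are used only for functions that vanish for $t\le-1$. For a weight $\omega(t)>0$ let
\begin{gather*}
\|f\|_{n;\omega}=\sum_{|\beta|\le n}\|\omega\p^\beta f\|_{L^2(\R\times\Omega_\pm)},\qquad\|f\|_{n,1;\omega}=\|f\|_{n;\omega}+\|\nabla f\|_{n;\omega},\\
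|f|_{n,s;\omega}=\sum_{|\alpha|\le n}\|\omega\bp^\alpha f\|_{L^2(\R;H^s(\Sigma))}.
\end{gather*}
We omit $\omega$ when it equals $1$, or when one weight is used throughout a definition or an argument. Constants in $\ls$ may depend on the equilibrium and on the indices, but not on the solution or on time cutoffs.

\section{Preliminaries}\label{sec3}

\subsection{Perturbed formulation around the steady state}

The linear parts of the mass defects are
\[
M_-=\int_{\Omega_-}\bar c^{-2}p+\rho^-\int_\Sigma\eta,\qquad M_+=-\int_{\Omega_+}m\,\p_t\varphi-\rho^+\int_\Sigma\eta .
\]
Given coefficients $\bc=(\varrho,w,a)$ and forces $\f=(f_1,\dots,f_6,F)$, we write $\Lin_\bc Z=\f$ for the linear system
\begin{align}
\p_tp+w\cdot\nabla p+\bar c^2\diverge(\bar\rho u)+M_-&=f_1&&\text{in }\Omega_-,\label{L1}\\
(\bar\rho+\varrho)\p_tu-\diverge(\Sv u-pI+F)+g\bar c^{-2}p\,e_3&=f_2&&\text{in }\Omega_-,\label{L2}\\
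\p_t\eta-u_3&=f_3&&\text{on }\Sigma,\label{L3}\\
(\Sv u-pI+F)e_3-(\rho^+D\varphi-\G\eta)e_3&=f_4&&\text{on }\Sigma,\label{L4}\\
mD^2\varphi-\diverge(\bar\rho\nabla\varphi)+a^{ij}\p_i\p_j\varphi-M_+&=f_5&&\text{in }\Omega_+,\label{L5}\\
\rho^+(\p_3\varphi-D\eta)-a^{3j}\p_j\varphi&=f_6&&\text{on }\Sigma,\label{L6}
\end{align}
together with the wall conditions $u=0$ at $x_3=-b$ and $\p_3\varphi=0$ at $x_3=\ell$.

Let $\bar B^{ij}$ be the symmetric matrix with $\bar B^{ij}\p_i\p_j=mD^2-\bar\rho\Delta$, and put $B=\bar B+a$. We call $\bc$ \emph{admissible} if $a$ is symmetric, $a^{3j}=0$ at $x_3=\ell$, $w_3=0$ on $\p\Omega_-$, and $\|\bc\|_{W^{1,\infty}}$ is below a small fixed constant. We denote by $\Q(\bc,Z)$ the force with
\[
f_1=w\cdot\nabla p,\qquad f_2=\varrho\,\p_tu,\qquad f_5=a^{ij}\p_i\p_j\varphi,\qquad f_6=-a^{3j}\p_j\varphi
\]
and all other entries zero. Thus $\Lin_\bc Z=\f$ is equivalent to $\Lin_0Z=\f^\sharp$, where $\f^\sharp:=\f-\Q(\bc,Z)$.

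We now put \eqref{main} in this form. For a vector field $V$ let
\[
W[V]=\Big(V_1,\,V_2,\,J^{-1}\big(V\cdot\n-\mathcal P(V\cdot\n|_\Sigma)\big)\Big).
\]
Its third component vanishes on $\Sigma$. If $\p_t\eta=V\cdot\n$ on $\Sigma$, then $\p_t+W[V]\cdot\nabla$ is the material derivative along $V$ in the flattened coordinates. For small $Z$ satisfying the wall conditions, define $\bc(Z)$ by
\[
\varrho=J\rho_--\bar\rho_-,\qquad w=W[u],\qquad a^{ij}=\bar\rho_+J\big(c_+^{-2}\mathsf w^i\mathsf w^j-(\A^T\A)_{ij}\big)-\bar B^{ij}.
\]
Here $\mathsf w=(1,W[v])$, $v=U+\nabla_\A\varphi$, the density $\rho_+$ is given by \eqref{bern}, and $(\A^T\A)_{ij}=0$ if $i=0$ or $j=0$. These coefficients are admissible. On $\Sigma$ the entries $a^{3j}$ depend only on $\nabla_*\eta$, and
\begin{equation}\label{conormal}
\rho^+\p_3\varphi-a^{3j}\p_j\varphi=\rho^+\n\cdot\nabla_\A\varphi .
\end{equation}
Define the force $\NL(Z)$ by
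\begin{align*}
f_1&=\bar\rho\bar c^2\diverge u-\rho_-c_-^2\diverge_\A u+g(\bar\rho^\theta-\bar\rho)u_3+M_--\mathcal M_-,\\
f_2&=-J\rho_-w\cdot\nabla u-g\big(J(\rho_--\bar\rho^\theta)-\bar c^{-2}p\big)e_3,\\
F&=(\Sv_\A u-pI)J\A-(\Sv u-pI),\qquad f_3=-u\cdot\nabla_*\eta,\qquad f_6=0,\\
f_4&=\big(P_-(\bar\rho_-^\theta)-P_+(\rho_+)+\sigma\mathcal H\big)\n-(\rho^+D\varphi-\G\eta)e_3,\\
f_5&=b^{ij}\,\p_i\p_j\theta\,\p_3\varphi+g(m-\bar\rho c_+^{-2})\p_3\varphi+\mathcal M_+-M_+ .
\end{align*}
The term with $b^{ij}$ collects the terms containing $\p^2\theta$ that the chain rule produces in $-\bar\rho J$ times the right side of \eqref{wave}. The $b^{ij}$ are smooth functions of $(x_3,\theta,\p\theta,\p\varphi)$. Every entry of $\NL(Z)$ is at least quadratic in $Z$.

\begin{lemma}\label{equiv}
Let $Z$ be a small classical solution of
\begin{equation}\label{NLP}
\Lin_{\bc(Z)}Z=\NL(Z).
\end{equation}
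Then $\mathcal M_\pm'=-\kappa_\pm(t)\mathcal M_\pm$ with $\kappa_\pm>0$. The solutions of \eqref{NLP} with $\mathcal M_\pm=0$ are exactly the irrotational solutions of \eqref{main} with $\mathcal M_\pm=0$.
\end{lemma}

\begin{proof}
By \eqref{L3}, \eqref{L6} and \eqref{conormal}, we have $\p_t\eta=u\cdot\n=v\cdot\n$. So $W[u]$ and $W[v]$ give the material derivatives. Since $\diverge(J\A)=0$, equations \eqref{L2} and \eqref{L4} are the viscous momentum equation and the stress condition. In Eulerian coordinates, \eqref{L1} and \eqref{L5} say that
\[
\p_t\rho_-+\diverge(\rho_-u)=-\frac{\mathcal M_-}{c_-^2},\qquad\p_t\rho_++\diverge(\rho_+v)=-\frac{\rho_+\mathcal M_+}{(\bar\rho_+J)\circ\Theta^{-1}} .
\]
Integrating over $\Omega_\pm(t)$ gives the equations for $\mathcal M_\pm$. All of these steps are reversible.
\end{proof}

The artificial mass terms thus vanish on physical solutions. Their purpose is to damp the mass defects of the iterates.

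\subsection{Estimates of the nonlinearities}

For any weight we define
\begin{align*}
[Z]_n&=\|p\|_n+\|u\|_{n,1}+|\eta|_{n,3/2}+|\p_t\eta|_{n,1/2}+\|\p\varphi\|_n,\qquad\|Z\|_n=[Z]_n+|\p\varphi|_{n,-1/2},\\
\|\f\|_n&=\|(f_1,f_2,F)\|_n+|(f_3,f_6)|_{n,1/2}+|f_4|_{n,-1/2}+\|f_5\|_{n-1,1},\\
\|\bc\|_n&=\|(\varrho,w,a)\|_n+\textstyle\sum_j|a^{3j}|_{n,1/2}.
\end{align*}
The trace theorem gives $\|Z\|_n\ls[Z]_{n+1}$. To record commutators, let $\C_n=\C_n(\bc,Z)$ be the sum of the following weighted norms:
\begin{itemize}
\item the $L^2$ norms of $|\p^\beta w||\p^{\beta'}p|$, $|\p^\beta\varrho||\p^{\beta'}u|$ and $|\p^\beta a||\p^{\beta'}\p\varphi|$, for $|\beta|,|\beta'|\le n$ and $|\beta|+|\beta'|\le n+1$;
\item the $L^2_tH^{1/2}(\Sigma)$ norms of $\bp^\alpha a^{3j}\,\bp^{\alpha'}\p_j\varphi$, for $|\alpha'|\le n-1$ and $|\alpha|+|\alpha'|\le n$.
\end{itemize}
By the Leibniz rule,
\begin{equation}\label{sharp}
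\|\f^\sharp\|_{n-1}\ls\|\f\|_n+\C_n .
\end{equation}

Let $r$ be the integer of Proposition \ref{decay}. Given $K\ge1$, put $N_1=N-r-1$ and $N_0=N_1-(K+1)r-1$. We take $N$ so large that $N_0\ge N/2+10$. Define
\begin{equation}\label{tri}
\tri{Z}_N=\|Z\|_{N;1/\tau}+\|Z\|_{N_1}+\|Z\|_{N_0;\tau^K},\qquad\tri{\f}_N=\|\f\|_N+\|\f\|_{N_1;\tau^K},
\end{equation}
and define $\tri{\bc}_N$ in the same way as $\tri Z_N$. When $N$ is lowered, $N_1$ and $N_0$ are lowered by the same amount.

\begin{lemma}\label{nonlin}
If $\tri Z_N$ and $\tri{Z'}_N$ are small, then
\begin{gather}
\tri{\bc(Z)-\bc(Z')}_N\ls\tri{Z-Z'}_N,\qquad\tri{\NL(Z)-\NL(Z')}_N\ls(\tri Z_N+\tri{Z'}_N)\tri{Z-Z'}_N .\label{nl1}
\end{gather}
For all $\bc$ and $Z$,
\begin{gather}
\C_N+\C_{N_1;\tau^K}\ls\tri{\bc}_N\tri Z_N,\qquad\tri{\Q(\bc,Z)}_{N-1}\ls\tri\bc_{N-1}\tri Z_N .\label{nl2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|(\theta,\p\theta)\|_{n,1}\ls\|Z\|_n$ and $\|\mathcal Pf\|_n\ls|f|_{n,-1/2}$. Apart from the mass terms, each quantity in the first column below is a smooth function of $x_3$ and of the arguments in the second column. Those arguments are bounded by $\|Z\|_n$ in the norm of the third column.
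\[
\begin{array}{l|l|l}
f_3,\ a^{3j}|_\Sigma&u,\ \nabla_*\eta&|\cdot|_{n,1/2}\\
f_4,\ u\cdot\n|_\Sigma,\ v\cdot\n|_\Sigma&u,\ \eta,\ \p_t\eta,\ \nabla_*\eta,\ \nabla_*^2\eta,\ \p\varphi&|\cdot|_{n,-1/2}\\
\varrho,\ w,\ a,\ f_1,\ f_2,\ F&p,\ u,\ \nabla u,\ \theta,\ \p\theta,\ \p\varphi,\ \mathcal P(u\cdot\n),\ \mathcal P(v\cdot\n)&\|\cdot\|_n\\
f_5&\theta,\ \p\theta,\ \p^2\theta,\ \p\varphi&\|\cdot\|_{n-1,1}
\end{array}
\]
The differences $\mathcal M_\pm-M_\pm$ are spatial integrals of quadratic expressions in the arguments of the third row.

Expand a derivative by the chain and Leibniz rules. In each product, at most one factor carries more than $N/2+1$ derivatives. By Sobolev embedding, every other factor is $O(\tau^{-K})$ in $W^{1,\infty}$, with a constant controlled by the last norm in $\tri\cdot_N$. Multiplication by a Lipschitz function is bounded on $L^2$, $H^1$ and $H^{\pm1/2}$. This proves the estimate for $\bc$.

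The remaining expressions always contain at least two factors. One decaying factor improves the weight of the highest factor from $1/\tau$ to $1$ at level $N$, and from $1$ to $\tau^K$ at level $N_1$. This proves the other estimates. Differences are handled by the mean value theorem.
\end{proof}

\section{Horizontal energy evolution}\label{sec4}

\subsection{The energy identity}

For admissible $\bc$ define
\begin{multline*}
E(Z)=\int_{\Omega_-}\Big(\frac{p^2}{\bar\rho\bar c^2}+(\bar\rho+\varrho)|u|^2\Big)+\int_{\Omega_+}\Big(B^{00}(\p_t\varphi)^2-\sum_{i,j\ge1}B^{ij}\p_i\varphi\p_j\varphi\Big)\\
+\int_\Sigma\big(\eta\,\G\eta+2\rho^+\varphi\,U\cdot\nabla_*\eta\big).
\end{multline*}
Korn's inequality for the deviatoric gradient (see the appendix of \cite{JTW}) states that $\|u\|_{H^1}^2\ls\int_{\Omega_-}\Sv u:\nabla u$ whenever $u=0$ at $x_3=-b$.

\begin{lemma}\label{energy}
If $\Lin_\bc Z=\f$, then
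\begin{multline}\label{id}
\frac12\frac{dE}{dt}+\int_{\Omega_-}\Sv u:\nabla u=\int_{\Omega_-}\Big(\frac{p(f_1-M_-)}{\bar\rho\bar c^2}+f_2\cdot u-F:\nabla u\Big)+\int_{\Omega_+}(f_5+M_+)\p_t\varphi\\
+\int_\Sigma\big(f_4\cdot u+(\G\eta-\rho^+D\varphi)f_3-f_6\p_t\varphi\big)+R_\bc,
\end{multline}
where $|R_\bc|\ls\int_{\Omega_-}\big((|w|+|\nabla w|)p^2+|\p_t\varrho||u|^2\big)+\int_{\Omega_+}|\p a||\p\varphi|^2$. Moreover,
\begin{equation}\label{mass}
M_-'+\Big(\int_{\Omega_-}\bar c^{-2}\Big)M_-=\int_{\Omega_-}\bar c^{-2}f_1^\sharp+\rho^-\int_\Sigma f_3,\qquad M_+'+|\Omega_+|M_+=\int_\Sigma f_6^\sharp-\int_{\Omega_+}f_5^\sharp .
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{L2} by $u$ and integrate. Since $\bar\rho'=-gm$, the pressure terms combine into $-\int\bar\rho^{-1}p\diverge(\bar\rho u)$, which we evaluate by \eqref{L1}. The transport term has no boundary contribution, because $w_3=0$ on $\p\Omega_-$.

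Write \eqref{L5} as $\p_i(B^{ij}\p_j\varphi)=f_5+M_++\p_ia^{ij}\p_j\varphi$ and multiply by $\p_t\varphi$. By \eqref{L3}, \eqref{L4} and \eqref{L6}, the interface terms on the left that do not involve $\f$ add up to
\[
\int_\Sigma\G\eta\,\p_t\eta+\rho^+\big(D\eta\,\p_t\varphi-D\varphi\,\p_t\eta\big)=\frac12\frac d{dt}\int_\Sigma\big(\eta\G\eta+2\rho^+\varphi\,U\cdot\nabla_*\eta\big).
\]
This proves \eqref{id}. For \eqref{mass}, integrate $\bar c^{-2}$ times \eqref{L1} over $\Omega_-$ and \eqref{L5} over $\Omega_+$, and use \eqref{L3} and \eqref{L6}.
\end{proof}

\subsection{Energy positivity}

Let $\mathcal K=\{k\ne0:S(k)\le0\}$, a finite set, and let $\Pi$ be the projection onto these Fourier modes. Under \eqref{stable} we have $\Pi=0$. Fix $\beta_0\ge0$ with $S+\beta_0>0$ on $\mathcal K$.

\begin{lemma}\label{pos}
For admissible $\bc$,
\[
\|(p,u,\p\varphi)\|_{L^2}^2+\|\eta\|_{H^1}^2\ls E(Z)+\beta_0\|\Pi\eta\|_{L^2}^2+C(M_-^2+M_+^2).
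\]
\end{lemma}

\begin{proof}
Since $\bc$ is small, it suffices to treat $\bc=0$, one Fourier mode at a time. For $k\ne0$ put $\G_k=\sigma|k|^2-g\rj$ and $\kappa=U\cdot k$. The terms of $E$ that are not obviously positive satisfy
\begin{equation}\label{static}
Q_k(\hat\varphi)+\G_k|\hat\eta|^2+2\rho^+\re\big(i\kappa\hat\eta\,\overline{\hat\varphi(0)}\big)\ge\epsilon Q_k(\hat\varphi)+\Big(\G_k-\frac{(\rho^+\kappa)^2}{(1-\epsilon)\Lambda(k)}\Big)|\hat\eta|^2 .
\end{equation}
Here we used $Q_k(\hat\varphi)\ge\Lambda(k)|\hat\varphi(0)|^2$. Since $\kappa^2/\Lambda\ls|k|$, there is $\epsilon>0$ for which the last bracket, plus $\beta_0\mathbf 1_{\mathcal K}$, is $\gtrsim|k|^2$ for all $k\ne0$.

For $k=0$ let $\mathfrak m_\pm=\int m_\pm\,dx_3$. We claim that
\begin{equation}\label{S0}
S_0:=\frac{(\rho^-)^2}{\mathfrak m_-}+\frac{(\rho^+)^2}{\mathfrak m_+}-g\rj>0 .
\end{equation}
If $g>0$, then $g\mathfrak m_+=\rho^+-\bar\rho_+(\ell)<\rho^+$, so the second term exceeds $g\rho^+>g\rj$. If $g<0$, then $|g|\mathfrak m_-<\rho^-$, so the first term exceeds $|g|\rho^->g\rj$. The case $g=0$ is trivial.

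By the Cauchy--Schwarz inequality and the definition of $M_\pm$,
\[
\int\frac{|\hat p|^2}{\bar\rho\bar c^2}+\int m|\p_t\hat\varphi|^2\ge(1-\epsilon)\Big(\frac{(\rho^-)^2}{\mathfrak m_-}+\frac{(\rho^+)^2}{\mathfrak m_+}\Big)|\hat\eta|^2-C_\epsilon(M_-^2+M_+^2).
\]
Together with \eqref{S0}, this gives the claim for $k=0$.
\end{proof}

\section{Comparison estimates}\label{sec5}

The energy and dissipation control
\[
\mathcal T_n=\sum_{|\alpha|\le n}\big(\|\bp^\alpha p\|_0+\|\bp^\alpha u\|_{0,1}+\|\bp^\alpha\p\varphi\|_0\big)+|\eta|_{n,1}.
\]
We now show that $\mathcal T_n$ controls $\|Z\|_n$. In this section $\bc$ is admissible, $\Lin_\bc Z=\f$, $Z$ vanishes for sufficiently negative $t$, and $n\ge2$. All norms carry one weight $\omega$, equal to $1$, $1/\tau$ or $e^{-\gamma t}$ with $\gamma>0$.

\subsection{Vertical derivatives}

\begin{lemma}\label{normal}
If $[Z]_{n+1}$ is finite on bounded time intervals, then
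\[
[Z]_n\ls\mathcal T_n+\|\f\|_n+\C_n .
\]
The same holds, uniformly in $t_0$, when all norms are restricted to $t\le t_0$.
\end{lemma}

\begin{proof}
We work on $t\le t_0$. Let $\nu=4\mu/3+\mu'$. The third component of $\diverge\Sv u$ is $\nu\p_3\diverge u+\mu(\Delta_*u_3-\p_3\diverge_*u)$. We eliminate $\p_3\diverge u$ between the third component of \eqref{L2} and the $x_3$ derivative of \eqref{L1}. We also solve \eqref{L2} for $\p_3^2u$. The result is
\begin{equation}\label{MN}
\big(\p_t+w\cdot\nabla+\nu^{-1}\bar\rho\bar c^2\big)\p_3p=R_1,\qquad\p_3^2u=R_2+R_3 .
\end{equation}
Here $R_3$ is a constant matrix times $\nabla p$. The terms $R_1,R_2$ are linear combinations, with smooth coefficients depending on $x_3$, of
\[
p,\ u,\ \nabla u,\ \p_tu,\ \nabla\nabla_*u,\qquad\p_3f_1,\ f_2,\ \nabla F,\qquad\varrho\,\p_tu,\ \p_3w\cdot\nabla p .
\]
Put
\[
A_j=\sum_{i\le j}\sum_{|\alpha|\le n-i}\big(\|\bp^\alpha\p_3^ip\|_0+\|\bp^\alpha\p_3^iu\|_{0,1}\big),
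\]
so that $A_0\le\mathcal T_n$. Let $1\le j\le n$ and $|\alpha|\le n-j$. Apply $\bp^\alpha\p_3^{j-1}$ to the first equation in \eqref{MN}, multiply by $\omega^2\bp^\alpha\p_3^jp$, and integrate. The time derivative contributes a nonnegative amount, because $\omega$ is nonincreasing. The terms involving $w$ are controlled by $\C_n$, because $w_3=0$ on $\p\Omega_-$. Hence
\[
\|\bp^\alpha\p_3^jp\|_0\ls A_{j-1}+\|\f\|_n+\C_n .
\]
The second equation in \eqref{MN} then gives the same bound for $\bp^\alpha\p_3^{j+1}u$. The remaining terms of $A_j$ already occur in $A_{j-1}$. By induction we obtain the bound for $\|p\|_n+\|u\|_{n,1}$.

Equation \eqref{L5} expresses $\p_3^2\varphi$ through $\bp\p\varphi$, $\p\varphi$, $M_+$, $f_5$ and $a^{ij}\p_i\p_j\varphi$. Induction on the number of vertical derivatives therefore bounds $\|\p\varphi\|_n$.

Equation \eqref{L3} bounds $|\p_t\eta|_{n,1/2}$. This covers every term of $|\eta|_{n,3/2}$ that contains a time derivative. Finally, the third component of \eqref{L4} and the trace theorem bound $\sigma\Delta_*\eta$ in $L^2_tH^{n-1/2}(\Sigma)$.
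\end{proof}

\subsection{The trace of the gas pressure}

\begin{lemma}\label{trace}
If $[Z]_{n+1}<\infty$, then $|\p\varphi|_{n,-1/2}\ls[Z]_n+\|\f\|_n+\C_n$.
\end{lemma}

\begin{proof}
Consider $\bp^\alpha\p_j\varphi$ with $|\alpha|\le n$ and $j\le2$. Unless this is $\p_t^{n+1}\varphi$, either $|\alpha|<n$ or it contains a horizontal derivative. In both cases the usual trace theorem suffices.

The function $\psi=\omega\p_t^n\varphi$ satisfies $B^{ij}\p_i\p_j\psi=h+\p_tG$ with $G=\omega\p_t^{n-1}f_5$. The unweighted norms $\|\psi\|_1$, $\|h\|_0$ and $\|G\|_{0,1}$ are all bounded by the right side of the lemma. So Lemma \ref{rellich} bounds $\p_t^{n+1}\varphi$.

Finally, apply $\bp^\alpha$ to \eqref{L6} and solve for $\bp^\alpha\p_3\varphi$. This expresses it through quantities that are already bounded in $L^2_tH^{-1/2}(\Sigma)$.
\end{proof}

\section{A priori estimates}\label{sec6}

\subsection{Boundedness at the top level}

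Let $(\omega,\varpi)$ be either $(1/\tau,1)$ or $(e^{-\gamma t},e^{-\gamma t})$ with $\gamma>0$. In both cases $\omega\le\varpi$, and $-(\omega\varpi)'$ is a positive constant multiple of $\omega^2$.

\begin{Proposition}\label{top}
Let $\bc$ be admissible, and let $Z$ solve $\Lin_\bc Z=\f$ and vanish for sufficiently negative $t$.
\begin{enumerate}
\item If $n\ge2$ and $\|Z\|_{n+1;\omega}<\infty$, then
\begin{equation}\label{topest}
\|Z\|_{n;\omega}\ls I:=\|\f\|_{n;\varpi}+\C_{n;\varpi}+|\Pi\eta|_{n,0;\varpi}.
\end{equation}
\item Suppose that $Z,\bc,\f$ are smooth, that $\bc$ and $\f$ have compact support in time, and that $|\Pi\eta|_{n,0;\varpi}<\infty$ for all $n$. Then $\|Z\|_{n;\omega}<\infty$ for all $n$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1 -- The masses.} The right sides of \eqref{mass} and their first $n-1$ derivatives are bounded by $I$ in $L^2_t$ with weight $\varpi$. The equations are damped and $\varpi$ is nonincreasing. Hence $\|\varpi\p_t^jM_\pm\|_{L^2(\R)}\ls I$ for $j\le n$.

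\emph{Step 2 -- Tangential derivatives.} For $|\alpha|\le n$, the derivative $\bp^\alpha Z$ solves the same system with force $\bp^\alpha\f$ plus commutators. The commutators in \eqref{L1}, \eqref{L2} and \eqref{L5} are bounded by $\C_{n;\varpi}$ in $L^2$. The commutator in \eqref{L6} is bounded by $\C_{n;\varpi}$ in $L^2_tH^{1/2}$.

Apply \eqref{id} to $\bp^\alpha Z$ and add $\frac{\beta_0}2\frac d{dt}\|\Pi\bp^\alpha\eta\|_{L^2}^2$ to both sides. Multiply by $\omega\varpi$ and integrate in time. There is no contribution from $t=\infty$, because the weighted norms are finite. By Lemma \ref{pos}, Korn's inequality and Step 1, the sum of the left sides is at least $c\,\mathcal T_{n;\omega}^2-CI^2$.

On the right we put the weight $\varpi$ on the force and the weight $\omega$ on the solution. On $\Sigma$ we use the duality of $H^{1/2}$ and $H^{-1/2}$. Every term is then $\ls I\|Z\|_{n;\omega}$, except the one containing $\p_t^nf_5$. That derivative is not controlled by $\|f_5\|_{n-1,1}$.

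\emph{Step 3 -- The exceptional term.} Let $\psi=\p_t^n\varphi$ and $G=\p_t^{n-1}f_5$. Then
\[
\p_i(B^{ij}\p_j\psi)=\p_tG+h,\qquad\|G\|_{0,1;\varpi}+\|h\|_{0;\varpi}\ls I .
\]
We must bound $\iint\omega\varpi\,\p_tG\,\p_t\psi$. After an integration by parts in $t$, it suffices to bound $\iint\omega\varpi\,G\,\p_t^2\psi$. We substitute for $\p_t^2\psi$ from the equation; this step is a form of Alinhac's good unknown \cite{Al}.

The resulting term $G\p_tG/B^{00}$ is a time derivative up to $O(G^2)$. Every other second derivative of $\psi$ contains a spatial derivative, which we move onto $G$. The boundary terms vanish at $x_3=\ell$. On $\Sigma$ they are bounded by $|G|_{0,1/2;\varpi}|\p\psi|_{0,-1/2;\omega}$. So the exceptional term is $\ls I(\|Z\|_{n;\omega}+I)$.

\emph{Step 4 -- Completion.} We have shown that $\mathcal T_{n;\omega}^2\ls I(\|Z\|_{n;\omega}+I)$. Lemmas \ref{normal} and \ref{trace} give $\|Z\|_{n;\omega}\ls\mathcal T_{n;\omega}+I$. Young's inequality yields \eqref{topest}.

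For (2), write $\Lin_0Z=\f^\sharp$, where $\f^\sharp$ is smooth and compactly supported in time. By \eqref{mass}, $M_\pm$ and their derivatives decay exponentially. Repeat Step 2 for this system on $t\le t_0$. The terms containing $\f^\sharp$ are bounded independently of $t_0$. The terms containing $M_\pm$ and $\Pi\eta$ are handled by Young's inequality. The energy at $t_0$ has a favorable sign, up to $CM_\pm^2$. Hence $\mathcal T_{n;\omega}<\infty$ for all $n$, and Lemma \ref{normal} finishes the proof.
\end{proof}

\subsection{Decay at the lower levels}

\begin{Proposition}\label{decay}
Assume \eqref{stable} and \eqref{mono}. There is an integer $r$ with the following property. Let $n\ge2$ and $j\ge0$. Let $Z$ solve $\Lin_0Z=\f$ and vanish for $t\le-1$, and suppose that $\|Z\|_{n+(j+1)r;\tau^{-l}}<\infty$ for some $l$. Then
\[
\|Z\|_{n;\tau^j}\ls\|\f\|_{n+(j+1)r;\tau^j}.
\]
\end{Proposition}

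\begin{proof}
Take the Fourier transform in $(x_1,x_2)$ and the Laplace transform in $t$, with $0<\gamma=\re\lambda\le1$. We drop the hats. Put $\kappa=U\cdot k$ and
\[
X=\|p\|_{L^2}+\|u\|_{H^1}+|\eta|+\|\varphi'\|_{L^2}+(|\lambda|+|k|)\|\varphi\|_{L^2},
\]
with norms taken in $x_3$. Let $Y$ be the sum of the $L^2$ norms of $f_1,f_2,F,f_5$ and the moduli of $f_3,f_4,f_6$. We write $A\prec A'$, or $A=O(A')$, if $|A|\le C(1+|\lambda|+|k|)^CA'$ with $C$ independent of $\lambda$ and $k$. We will prove that $X\prec Y$.

\emph{Step 1 -- Dissipation.} By \eqref{mass}, $M_\pm\prec Y$. Repeat the proof of \eqref{id} with complex conjugates and take real parts. This replaces $\frac12\frac{dE}{dt}$ by $\gamma E$. Lemma \ref{pos} and Korn's inequality then give
\begin{equation}\label{diss}
\|u\|_{H^1}^2+\gamma X^2\prec R^2,\qquad R^2:=XY+Y^2 .
\end{equation}
It suffices to prove that $X\prec R$.

\emph{Step 2 -- Small $\lambda$.} Suppose that $|\lambda|\le1$, and let $q=p/\bar\rho$. Equation \eqref{L2} reads
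\[
\bar\rho\nabla q=\diverge(\Sv u+F)-\lambda\bar\rho u+f_2 .
\]
Hence $\|q'\|_{H^{-1}}+|k|\|q\|_{H^{-1}}\prec R$. So there is a constant $q_0$ with $\|q-q_0\|_{L^2}\prec R$, and we may take $q_0=0$ if $k\ne0$. Test \eqref{L2} and \eqref{L4} with $\zeta(x_3)e_3$, where $\zeta$ is a fixed smooth function with $\zeta(-b)=0$ and $\zeta(0)=1$. This gives
\begin{equation}\label{balance}
\rho^-q_0+\rho^+(\lambda+i\kappa)\varphi(0)-\G_k\eta=O(R).
\end{equation}

If $k\ne0$, multiply \eqref{balance} by $-\bar\eta$, test \eqref{L5} and \eqref{L6} with $\bar\varphi$, and add the real parts. The left side of \eqref{static} is then $O(RX+|\lambda|X^2)$. By \eqref{stable} and the proof of Lemma \ref{pos}, that left side is coercive. Therefore
\begin{equation}\label{smalll}
X^2\prec R^2+RX+|\lambda|X^2 .
\end{equation}

If $k=0$, integrating \eqref{L5} down from $x_3=\ell$ gives $\|\varphi'\|_{L^2}\prec Y+|\lambda|X$. Put $q_1=-\lambda\varphi(0)$. The bounds on $M_\pm$ and \eqref{balance} show that
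\[
\mathfrak m_-q_0+\rho^-\eta,\qquad\mathfrak m_+q_1-\rho^+\eta,\qquad\rho^-q_0-\rho^+q_1+g\rj\eta
\]
are all $O(R+|\lambda|X)$. Eliminating $q_0$ and $q_1$ gives $S_0\eta=O(R+|\lambda|X)$. By \eqref{S0}, we again obtain \eqref{smalll}.

It follows that there are fixed $\epsilon_1,s_1>0$ such that $X\prec R$ whenever $|\lambda|\le\epsilon_1\langle k\rangle^{-s_1}$.

\emph{Step 3 -- The remaining $\lambda$.} Now $|\lambda|^{-1}\prec1$. Equations \eqref{L1} and \eqref{L3} give $\|p\|_{L^2}+|\eta|\prec R$. Testing with $\zeta e_3$ again, and using \eqref{L6}, we get
\begin{equation}\label{cauchy}
|(\lambda+i\kappa)\varphi(0)|+|\varphi'(0)|\prec R .
\end{equation}
Write $\lambda+i\kappa=\gamma+i\xi$. By \eqref{diss}, $\gamma\|\varphi\|_{L^2}\prec R$. So \eqref{L5} becomes
\begin{equation}\label{ode}
(\bar\rho\varphi')'+\bar\rho V\varphi=h,\qquad\varphi'(\ell)=0,\qquad V=\frac{\xi^2}{\bar c^2}-|k|^2,\qquad\|h\|_{L^2}\prec R .
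\end{equation}
By \eqref{mono}, $V$ is nonincreasing.

Suppose first that $k\ne0$ and $\xi^2\le\bar c_+(0)^2|k|^2/2$. Then $V\le-|k|^2/2$. Testing \eqref{ode} with $\bar\varphi$ and using the bound on $\varphi'(0)$ gives $\|\varphi\|_{H^1}\prec R$.

In all other cases $|\lambda+i\kappa|^{-1}\prec1$, so \eqref{cauchy} bounds both $\varphi(0)$ and $\varphi'(0)$. Choose $z\in[0,\ell]$ with $V\ge0$ on $(0,z)$ and $V\le0$ on $(z,\ell)$. On $(0,z)$ the function $e=|\varphi'|^2+V|\varphi|^2$ satisfies
\[
e'=-2\frac{\bar\rho'}{\bar\rho}|\varphi'|^2+V'|\varphi|^2+\frac2{\bar\rho}\re(h\bar\varphi')\le Ce+|h|^2 .
\]
The constant $C$ does not depend on $\lambda$ or $k$. Gronwall's inequality gives $|\varphi'|\prec R$ on $[0,z]$, and then also $|\varphi|\prec R$ there. On $(z,\ell)$, testing with $\bar\varphi$ gives
\[
\int_z^\ell\bar\rho|\varphi'|^2\le|\bar\rho\varphi\varphi'|(z)+\int_z^\ell|h||\varphi| .
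\]
Together with the bound on $\varphi(z)$, this yields $\|\varphi\|_{H^1}\prec R$. Thus $X\prec R$ in every case.

\emph{Step 4 -- Return to the time domain.} Apply Plancherel's theorem and let $\gamma\downarrow0$. We obtain $\mathcal T_{n+1}\ls\|\f\|_{n+r}$ for some $r\ge2$ independent of $n$. Lemma \ref{normal} gives $\|Z\|_n\ls[Z]_{n+1}\ls\|\f\|_{n+r}$, which is the case $j=0$.

For $j\ge1$, let $\varphi_0(t)$ be the spatial mean of $\varphi$ and put
\[
Z^{(j)}=\Big(\tau^jp,\ \tau^ju,\ \tau^j\eta,\ \tau^j(\varphi-\varphi_0)+\int_{-1}^t\tau^j\varphi_0'\Big).
\]
By Poincar\'e's inequality, $\Lin_0Z^{(j)}=\tau^j\f+\mathbf g$ with $\|\mathbf g\|_{n+r}\ls\|Z\|_{n+r;\tau^{j-1}}$. The case $j=0$ now gives
\[
\|Z\|_{n;\tau^j}\ls\|\f\|_{n+r;\tau^j}+\|Z\|_{n+r;\tau^{j-1}},
\]
and induction on $j$ completes the proof.
\end{proof}

\subsection{The combined estimate}

\begin{theorem}\label{apriori}
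Assume \eqref{stable} and \eqref{mono}. Let $\bc$ be admissible with $\tri\bc_N$ sufficiently small. Let $Z$ solve $\Lin_\bc Z=\f$ and vanish for $t\le-1$, and suppose that $\tri Z_N+\|Z\|_{N+1;1/\tau}<\infty$. Then $\tri Z_N\ls\tri\f_N$.
\end{theorem}

\begin{proof}
Since $\Pi=0$, Proposition \ref{top} gives $\|Z\|_{N;1/\tau}\ls\|\f\|_N+\C_N$. Apply Proposition \ref{decay} to $\Lin_0Z=\f^\sharp$, with $j=0$ and with $j=K$. By \eqref{sharp},
\[
\|Z\|_{N_1}\ls\|\f\|_N+\C_N,\qquad\|Z\|_{N_0;\tau^K}\ls\|\f\|_{N_1;\tau^K}+\C_{N_1;\tau^K}.
\]
Add the three estimates and absorb the commutator terms by \eqref{nl2}.
\end{proof}

\section{Proof of main results}\label{sec7}

\subsection{Proof of Theorem \ref{thm1}}

Choose $N$ so large that $N_0\ge\max\{N/2+12,\,s+5\}$. The estimates above then hold at both levels $N$ and $N-2$. Put $\epsilon=\mathfrak E_{s'}(0)$, which we may assume to be positive.

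\emph{Step 1 -- The data.} Normalize $\phi_0$ to have mean zero, and compute $Z_j=\p_t^jZ(0)$ from the equations. Let $\zeta\in C_c^\infty(-1,1)$ equal $1$ near $0$, and form the Borel series
\[
Z^a=\sum_j\zeta(\lambda_jt)\frac{t^j}{j!}Z_j .
\]
We take $\lambda_j=1$ for $j\le N+5$, and let the remaining $\lambda_j$ grow rapidly. If $s'$ is large enough in terms of $N$, then $Z^a$ is smooth and $\|Z^a\|_{C^{N+5}}\ls\epsilon$.

By compatibility, $Z^a$ satisfies the wall conditions. Define the residual $\mathbf r$, with vanishing entry $F$, by
\[
\Lin_{\bc(Z^a)}Z^a=\NL(Z^a)+\mathbf r .
\]
Compatibility and the condition $\mathcal M_\pm(0)=0$ imply that $\mathbf r$ vanishes to infinite order at $t=0$. Hence $\f_0=\mathbf 1_{\{t\le0\}}\mathbf r$ is smooth, is supported in $-1\le t\le0$, and satisfies $\tri{\f_0}_N\ls\epsilon$.

\emph{Step 2 -- Iteration.} For $T\ge1$, let $\chi_T$ be a translate of a fixed smooth function, equal to $1$ for $t\le T$ and to $0$ for $t\ge T+1$. Put $Z^0=Z^a$. Lemma \ref{solve} defines smooth iterates, vanishing for $t\le-1$, by
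\[
\Lin_{\chi_T\bc(Z^j)}Z^{j+1}=\chi_T\NL(Z^j)+\f_0 .
\]
By the uniqueness part of that lemma, every iterate equals $Z^a$ for $t\le0$. By Propositions \ref{top}(2) and \ref{decay}, all of its polynomially weighted norms are finite. Theorem \ref{apriori} and Lemma \ref{nonlin} give
\[
\tri{Z^{j+1}}_N\le C\epsilon+C\tri{Z^j}_N^2 .
\]
For small $\epsilon$ it follows that $\tri{Z^j}_N\ls\epsilon$, uniformly in $j$ and $T$. In particular the iteration is well defined.

The difference of two successive iterates solves
\[
\Lin_{\chi_T\bc(Z^j)}(Z^{j+1}-Z^j)=\chi_T\Big(\NL(Z^j)-\NL(Z^{j-1})-\Q\big(\bc(Z^j)-\bc(Z^{j-1}),Z^j\big)\Big).
\]
Theorem \ref{apriori} at level $N-2$, with \eqref{nl1} and \eqref{nl2}, gives
\begin{equation}\label{contr}
\tri{Z^{j+1}-Z^j}_{N-2}\ls\epsilon\,\tri{Z^j-Z^{j-1}}_{N-2}.
\end{equation}
So the iterates converge to a limit $Z_T$ with $\tri{Z_T}_N\ls\epsilon$. This limit achieves the data and solves \eqref{NLP} on $[0,T]$.

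\emph{Step 3 -- Completion.} As $T\to\infty$, a subsequence of $Z_T$ converges locally in $C^3$ to a global solution $Z$ of \eqref{NLP} with $\tri Z_N\ls\epsilon$. By Lemma \ref{equiv}, $\mathcal M_\pm\equiv0$ and $Z$ gives a solution of \eqref{main}. Sobolev embedding yields $\mathfrak E_s(t)\ls\tau^{-K}\|Z\|_{N_0;\tau^K}$, which is the asserted decay.

Finally, consider another irrotational solution with the same data whose norm \eqref{tri} on $t\ge0$ is small. Its time derivatives at $t=0$ are determined by the equations. Extending it by $Z^a$ therefore gives a solution of the same forced problem that is small in $\tri\cdot_{N-1}$. The argument for \eqref{contr} shows that it equals $Z$. \qed

\subsection{Proof of Theorem \ref{thm2}}

We find a fastest growing mode and correct it to an exact solution, in the spirit of Guo and Strauss \cite{GS}. Condition \eqref{mono} is not used.

\emph{Step 1 -- The dispersion relation.} Fix $k\in\mathcal K$ and $\re\lambda>0$, and put $\kappa=U\cdot k$. We replace $\nabla$ by $(ik,\p_3)$. On fields in $H^1(-b,0)$ that vanish at $-b$, consider the form
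\[
\mathfrak a_\lambda(u,\tilde u)=\int\lambda\bar\rho\,u\cdot\overline{\tilde u}+\Sv u:\overline{\nabla\tilde u}+\frac{\bar c^2}{\lambda\bar\rho}\diverge(\bar\rho u)\,\overline{\diverge(\bar\rho\tilde u)} .
\]
It arises from eliminating $p$ between \eqref{L1} and \eqref{L2}, and its real part is coercive on $H^1$. Let $u_\lambda$ have third component $1$ at $x_3=0$ and satisfy $\mathfrak a_\lambda(u_\lambda,\tilde u)=0$ whenever $\tilde u_3(0)=0$. Then
\[
z(\lambda):=\mathfrak a_\lambda(u_\lambda,\tilde u),\qquad\tilde u_3(0)=1,
\]
does not depend on $\tilde u$ and is holomorphic. Taking $\tilde u=u_\lambda$ gives $\re z\gtrsim\|u_\lambda\|_{H^1}^2\gtrsim1$. Since $k\ne0$, we may also take a fixed $\tilde u$ with $\diverge(\bar\rho\tilde u)=0$. For $|\lambda|\le1$ this gives $|z|\ls\|u_\lambda\|_{H^1}$, so $z$ is bounded there.

Next let $\varphi_\lambda\in H^1(0,\ell)$ solve
\[
\int m(\lambda+i\kappa)^2\varphi_\lambda\bar\psi+\bar\rho\nabla\varphi_\lambda\cdot\overline{\nabla\psi}=-\rho^+(\lambda+i\kappa)\bar\psi(0)\qquad\text{for all }\psi\in H^1(0,\ell).
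\]
This problem is uniquely solvable. Indeed, if we take $\psi=\varphi_\lambda$ and multiply by $\bar\lambda$, the real part of the left side is $\re\lambda\,\big(|\lambda|^2\int m|\varphi_\lambda|^2+Q_k(\varphi_\lambda)\big)$. The problem is also coercive at $\lambda=0$, so $\varphi_\lambda$ is continuous there. Put
\[
d_k(\lambda)=\lambda z(\lambda)+\G_k-\rho^+(\lambda+i\kappa)\varphi_\lambda(0).
\]
A zero of $d_k$ gives a smooth solution of $\Lin_0Z=0$ with $\eta=e^{\lambda t+ik\cdot x}$. As $\lambda\to0$ we have $d_k(\lambda)\to S(k)$. The identity for $\varphi_\lambda$ just described gives
\[
\re\big(\bar\lambda(d_k-S(k))\big)\ge|\lambda|^2\re z+\re\lambda\,\Big(Q_k(\varphi_\lambda)+2\rho^+\kappa\im\varphi_\lambda(0)+\frac{(\rho^+\kappa)^2}{\Lambda(k)}\Big).
\]
The last bracket is nonnegative by the definition of $\Lambda$. Hence, for some $c_0>0$,
\begin{equation}\label{pr}
\re\frac{d_k(\lambda)-S(k)}{\lambda}\ge c_0,\qquad\text{and so}\qquad|d_k(\lambda)|\ge c_0|\lambda|-|S(k)| .
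\end{equation}

\emph{Step 2 -- A growing mode.} Suppose that $S(k)<0$, and put
\[
\Phi(\lambda)=\frac{|S(k)|\,\lambda}{d_k(\lambda)-S(k)}.
\]
The fixed points of $\Phi$ are the zeros of $d_k$. By \eqref{pr}, $\Phi$ maps the open right half-plane into the closed disc $\Delta$ with diameter $[0,|S(k)|/c_0]$. For $\delta>0$, Brouwer's theorem gives $\lambda_\delta\in\Delta+\delta$ with $\lambda_\delta=\Phi(\lambda_\delta)+\delta$. Since $\re\Phi\ge0$, we have $|\Phi(\lambda_\delta)|\le|\lambda_\delta|$.

On the other hand, $|\Phi(\lambda)|>|\lambda|$ for small $\lambda$, because $d_k(\lambda)\to S(k)$. So a limit point of $\lambda_\delta$ as $\delta\to0$ lies in $\Delta\setminus\{0\}$. It has positive real part and is a zero of $d_k$.

By \eqref{pr}, the zeros of the functions $d_k$ with $k\in\mathcal K$ form a bounded set. Choose one with maximal real part $\gamma_0>0$, and let $Z_1$ be the real part of the corresponding solution. From now on $\gamma=\frac32\gamma_0$ and $\omega=\varpi=e^{-\gamma t}$. By \eqref{pr} and compactness, $|d_k|\gtrsim1$ on $\re\lambda\ge\gamma$ for all $k\in\mathcal K$.

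\emph{Step 3 -- A linear estimate.} Let $\bc$ and $\f$ be smooth and compactly supported in time, with $\bc$ admissible. Let $Z$ be the solution of $\Lin_\bc Z=\f$ given by Lemma \ref{solve}. By \eqref{id} and Gronwall's inequality, its energy grows at most exponentially.

For $k\in\mathcal K$ and large $\re\lambda$, solve the two variational problems of Step 1 with the force $\f^\sharp$. This gives $d_k\hat\eta=\mathfrak F_k$, where $\mathfrak F_k$ is holomorphic in $\re\lambda>0$. By the Lax--Milgram lemma, on $\re\lambda\ge\gamma$ it is bounded by a fixed power of $1+|\lambda|$ times the norm of the transform of $\f^\sharp$. The Paley--Wiener theorem shows that $|\Pi\eta|_{n,0;\omega}<\infty$ for all $n$, and that
\[
|\Pi\eta|_{0,0;\omega}\ls\|\f^\sharp\|_{r';\omega}
\]
for a fixed integer $r'$. So both parts of Proposition \ref{top} apply. Interpolation in time gives, for every $\delta>0$,
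\[
|\Pi\eta|_{n,0;\omega}\le\delta\|Z\|_{n;\omega}+C_\delta|\Pi\eta|_{0,0;\omega}.
\]
With \eqref{sharp} and \eqref{topest} we conclude that
\begin{equation}\label{unst}
\|Z\|_{n;\omega}\ls\|\f\|_{n;\omega}+\C_{n;\omega}\qquad\text{for }n\ge r'+2 .
\end{equation}

\emph{Step 4 -- The nonlinear solution.} Fix a large $N$ and a small $\epsilon>0$. Let $\chi_T$ equal $1$ on $[-T,0]$, be supported in $[-T-1,1]$, and have derivatives bounded uniformly in $T$. Put $W^0=0$ and $Z^j=\epsilon Z_1+W^j$. Define $W^{j+1}$, vanishing for $t\le-T-1$, by
\[
\Lin_{\chi_T\bc(Z^j)}W^{j+1}=\chi_T\Big(\NL(Z^j)-\Q\big(\bc(Z^j),\epsilon Z_1\big)\Big).
\]
Suppose that $\|W^j\|_{N;\omega}\le\epsilon$. On $t\le1$, all factors built from $Z^j$ with at most $N/2+1$ derivatives are $O(\epsilon e^{\gamma_0t})$ in $W^{1,\infty}$. On the same interval, the norm $\|Z^j\|_N$ with weight $e^{-\gamma_0t/2}$ is $O(\epsilon)$.

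The product argument of Lemma \ref{nonlin} therefore bounds the right side by $C\epsilon^2$ in $\|\cdot\|_{N;\omega}$. It also bounds $\C_{N;\omega}$ by $C\epsilon\|W^{j+1}\|_{N;\omega}$. By \eqref{unst},
\[
\|W^{j+1}\|_{N;\omega}\le C\epsilon^2\le\epsilon .
\]
As in \eqref{contr}, the same estimates at level $N-2$ show that the iteration contracts.

Let $j\to\infty$, and then $T\to\infty$ along a subsequence. We obtain a solution $Z=\epsilon Z_1+W$ of \eqref{NLP} on $t\le0$ with $\|W\|_{N;\omega}\ls\epsilon^2$. Hence $\mathfrak E_s(t)\ls\epsilon e^{\gamma_0t}$ and $\|\eta(0)\|_{L^2}\gtrsim\epsilon$. By Lemma \ref{equiv}, $|\mathcal M_\pm|$ is nonincreasing in time. It tends to $0$ as $t\to-\infty$, so it vanishes identically. Thus $Z$ gives a solution of \eqref{main}. \qed

\appendix
\section{Analytic tools}

\subsection{A trace estimate}

We use the Coifman--Meyer commutator estimate \cite{CM}. If $\Xi$ is a Fourier multiplier in $(t,x_1,x_2)$ with symbol in the class $S^0$, then
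\[
\|[\Xi,b]\,\bp f\|_{L^2}\ls\|b\|_{W^{1,\infty}}\|f\|_{L^2}.
\]

\begin{lemma}\label{rellich}
Let $a$ be admissible. Let $\psi\in H^2(\R\times\Omega_+)$ satisfy $B^{ij}\p_i\p_j\psi=h+\p_tG$. Then, in unweighted norms,
\[
|\p_t\psi|_{0,-1/2}\ls A:=\|\psi\|_1+\|h\|_0+\|G\|_{0,1}.
\]
\end{lemma}

\begin{proof}
After dividing by $-B^{33}$, we may assume that $B^{33}=-1$. Let $\chi_0\in C_c^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$. Let $\Xi$ have the symbol $\chi_0(L\langle k\rangle/\xi)$, where $\xi$ is dual to $t$ and $L$ is a large constant. The symbol of $1-\Xi$ is supported in $|\xi|\le L\langle k\rangle$. So the usual trace theorem gives $|(1-\Xi)\p_t\psi|_{0,-1/2}\ls A$.

Put $\Psi=\Xi\psi$. Every second derivative with a variable coefficient contains a tangential derivative. The commutator estimate therefore gives
\[
B^{ij}\p_i\p_j\Psi=\tilde h+\p_t\Xi G,\qquad\|\tilde h\|_0\ls A .
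\]
Multiply by $\zeta(x_3)\p_3\Psi$, where $\zeta$ is smooth with $\zeta(0)=1$ and $\zeta(\ell)=0$, and integrate by parts. In the term with $G$, integrate by parts once in $t$ and once in $x_3$. The result is
\[
\int_{\R\times\Sigma}\Big((\p_3\Psi)^2+\sum_{i,j\le2}B^{ij}\p_i\Psi\,\p_j\Psi\Big)\ls A^2+A\,|\p_t\Psi|_{0,0}.
\]
We have $B^{00}\gtrsim1$ and $|\nabla_*\Psi|_{0,0}\le2L^{-1}|\p_t\Psi|_{0,0}$. For large $L$ the left side is thus $\gtrsim|\p_t\Psi|_{0,0}^2$, and so $|\p_t\Psi|_{0,0}\ls A$.
\end{proof}

\subsection{Solvability of the linear problem}

\begin{lemma}\label{solve}
Let $\bc$ be smooth and admissible. Let $\f$ be smooth and vanish for $t\le t_*$. Then $\Lin_\bc Z=\f$ has a smooth solution that vanishes for $t\le t_*$. On each interval $t\le t_0$ it is the only such solution.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{id}, \eqref{mass}, Lemma \ref{pos} and Gronwall's inequality. For existence we work on a bounded interval $[t_*,t_1]$. Constants may depend on this interval, on $\bc$, and on $n$.

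First let $p$ be a given smooth function vanishing for $t\le t_*$. We solve \eqref{L2}--\eqref{L6} by the Galerkin method. For $u$ and $\varphi$ we use finitely many horizontal Fourier modes times polynomials in $x_3$, which vanish at $-b$ in the case of $u$. We use the same Fourier modes for $\eta$, and we put \eqref{L5} in divergence form. The approximate problems are linear ODEs.

The Galerkin spaces are invariant under $\nabla_*$. We may therefore apply $\bp^\alpha$ and test with $(\bp^\alpha u,\bp^\alpha\p_t\varphi)$, as in Lemma \ref{energy}. The energy without its $p$ term is coercive once we add $C\|\eta\|_{L^2}^2$. Two kinds of terms need an integration by parts in $t$: the boundary terms that pair $f_3$ or $f_6$ with $\p_t\varphi$, and the commutators
\[
\int_{\Omega_+}[\bp^\alpha,B^{ij}]\p_j\varphi\;\p_i\bp^\alpha\p_t\varphi,\qquad i\ge1 .
\]
Afterwards the commutators involve at most $|\alpha|$ tangential derivatives of $\p\varphi$. Induction on $|\alpha|$ and Gronwall's inequality bound all tangential derivatives in the energy space, uniformly in the approximation.

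In the limit we obtain a weak solution. Equations \eqref{L2} and \eqref{L5} can be solved for $\p_3^2u$ and $\p_3^2\varphi$, so this solution is smooth. If two choices of $p$ differ by $\delta p$, the same estimates give
\[
\|\delta u\|_{n,1}+|\delta\eta|_{n,0}\le C\|\delta p\|_n\qquad\text{on }t\le t_0,\quad\text{for every }t_0\le t_1 .
\]

Given this solution, define $\tilde p$ by the transport equation
\[
\p_t\tilde p+w\cdot\nabla\tilde p=f_1-\bar c^2\diverge(\bar\rho u)-M_-,
\]
with $\tilde p=0$ for $t\le t_*$. Since $w$ is tangent to $\p\Omega_-$, it is solved by characteristics. The standard estimate for it gives
\[
\|\delta\tilde p\|_{H^n(t\le t_0)}^2\le C\int_{t_*}^{t_0}\|\delta p\|_{H^n(t\le t')}^2\,dt' .
\]
The iterates of the map $p\mapsto\tilde p$ therefore converge in $H^n$ for every $n$. Their limit gives the required solution.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989).
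\bibitem{B} J. T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Rational Mech. Anal.} 84 (1984).
\bibitem{Be} T. B. Benjamin, The threefold classification of unstable disturbances in flexible surfaces bounding inviscid flows, \emph{J. Fluid Mech.} 16 (1963).
\bibitem{CM} R. Coifman, Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires, \emph{Ann. Inst. Fourier} 28 (1978).
\bibitem{CS} J.-F. Coulombel, P. Secchi, Nonlinear compressible vortex sheets in two space dimensions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).
\bibitem{Co} D. Coutand, Global existence and convergence near equilibrium for the moving interface problem between Navier--Stokes and the linear wave equation, arXiv:2409.20468.
\bibitem{FJ} T. Funada, D. D. Joseph, Viscous potential flow analysis of Kelvin--Helmholtz instability in a channel, \emph{J. Fluid Mech.} 445 (2001).
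\bibitem{GS} Y. Guo, W. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} 48 (1995).
\bibitem{GT} Y. Guo, I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013).
\bibitem{JTW} J. Jang, I. Tice, Y. Wang, The compressible viscous surface-internal wave problem: stability and vanishing surface tension limit, \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{JTW2} J. Jang, I. Tice, Y. Wang, The compressible viscous surface-internal wave problem: nonlinear Rayleigh--Taylor instability, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
\bibitem{KO} I. Kukavica, W. S. O\.za\'nski, Global well-posedness and exponential decay for a fluid-structure model with small data, arXiv:2110.15284.
\bibitem{La} D. Lannes, A stability criterion for two-fluid interfaces and applications, \emph{Arch. Ration. Mech. Anal.} 208 (2013).
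\bibitem{Lax} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, \emph{J. Math. Phys.} 5 (1964).
\bibitem{MN} A. Matsumura, T. Nishida, Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids, \emph{Comm. Math. Phys.} 89 (1983).
\bibitem{Mi} J. W. Miles, On the generation of surface waves by shear flows. Part 3. Kelvin--Helmholtz instability, \emph{J. Fluid Mech.} 6 (1959).
\bibitem{Miy} S. Miyatake, Mixed problem for hyperbolic equation of second order, \emph{J. Math. Kyoto Univ.} 13 (1973).
\bibitem{QY} Y. Qin, P. Yao, Energy decay and global smooth solutions for a free boundary fluid-nonlinear elastic structure interface model with boundary dissipation, arXiv:1802.00592.
\bibitem{RM} M. Rabaud, F. Moisy, The Kelvin--Helmholtz instability, a useful model for wind-wave generation?, \emph{C. R. M\'ecanique} 348 (2020).
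\bibitem{St} B. Stevens, Short-time structural stability of compressible vortex sheets with surface tension, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
\bibitem{WTK} Y. Wang, I. Tice, C. Kim, The viscous surface-internal wave problem: global well-posedness and decay, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{ZZ} X. Zhang, E. Zuazua, Long-time behavior of a coupled heat-wave system arising in fluid-structure interaction, \emph{Arch. Ration. Mech. Anal.} 184 (2007).
\end{thebibliography}

\end{document}
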